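\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathfrak d}

\begin{document}
\title[Limit Theorems for the Number of Nodal Domains]{Limit Theorems for the Number of Nodal Domains of Random Spherical Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the limiting distribution of the number of nodal domains of Gaussian random waves on $\mathbb S^2$ with degrees in a window $[\ell-\eta,\ell]$, as $\ell\to\infty$. We prove a Central Limit Theorem whenever $\eta\to\infty$, however slowly; this includes the monochromatic ensembles. For random spherical harmonics ($\eta=0$) we show that every limit law is a non-degenerate Gaussian plus an independent weighted sum of chi-square variables, and that the second summand can occur only if the variance is of order $\ell^2$. Both results follow from a reduction principle: once its second and fourth Wiener chaos components are removed, the nodal count is always asymptotically Gaussian, with a polynomial rate. No percolation estimate is assumed.
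\end{abstract}
\maketitle

\begin{itemize}
\item \textbf{AMS Classification}: 60G60, 60F05, 60H07, 58J50, 33C55.
\item \textbf{Keywords and Phrases}: Nodal Domains, Random Waves, Spherical Harmonics, Central Limit Theorem, Reduction Principle, Wiener Chaos.
\end{itemize}

\section{Introduction and Main Results}

\subsection{The nodal count of random spherical waves}

Let $V_k$ be the space of real spherical harmonics of degree $k$, with orthonormal basis $\{Y_{km}\}$. For integers $\ell$ and $0\le\eta=\eta(\ell)\le\ell/2$, consider the isotropic field
\[
f(x)=c_{\ell,\eta}\sum_{k=\ell-\eta}^{\ell}\ \sum_{m=-k}^{k}a_{km}Y_{km}(x),\qquad x\in\mathbb S^2,
\]
where the $a_{km}$ are independent standard Gaussian variables and $c_{\ell,\eta}$ makes the variance equal to one. For $\eta=0$ this is the random spherical harmonic. The case $\eta\to\infty$, $\eta=o(\ell)$ is the monochromatic ensemble, and $\eta\asymp\ell$ gives the band-limited ensembles; see \cite{SW}.

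The fluctuations of \emph{local} geometric functionals of these fields are described by reduction principles. Cammarota and Marinucci \cite{CM1} proved that the number of critical values of a random spherical harmonic in a generic interval is asymptotically equivalent to its projection on the second Wiener chaos. For functionals which do not change when $f$ is multiplied by a constant, this projection vanishes. The fourth chaos then dominates for the nodal length \cite{W,MRW} and, as conjectured in \cite{CM1}, for the total number of critical points \cite{CM2}. In each case a Central Limit Theorem follows. The proofs start from a Kac--Rice formula.

No such formula is available for the number $N$ of \emph{nodal domains}, the connected components of $\{f\ne0\}$. Nazarov and Sodin \cite{NS1,NS2} established the law of large numbers, with $\E N\asymp\ell^2$. For $\eta=0$, the percolation model of Bogomolny and Schmit \cite{BS} predicts a variance of order $\ell^2$, and the bounds $\ell^{c}\lesssim\Var N\lesssim\ell^{4-2/15}$ are proved in \cite{NS1,NS3}. Variance bounds for planar waves are given in \cite{BMM2,BMM4}. Central Limit Theorems for component counts were obtained by Beliaev, McAuley and Muirhead \cite{BMM3} under fast decay of correlations, and by McAuley \cite{Mc} for integrable covariances. McAuley and Muirhead \cite{MM} treated the discrete Gaussian free field by a chaos expansion. None of our ensembles has a local limit with integrable covariance. When $\eta=o(\ell)$ the limit is Berry's random wave, whose covariance oscillates and decays only as the inverse square root of the distance. To our knowledge, no distributional limit theorem for $N$ was known in this setting; see the discussion in \cite[Section 1.2]{BMM4}.

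\subsection{Statement of the main results}

Write $\sigma^2=\Var N$, and let $Z$ be a standard Gaussian variable.

\begin{theorem}\label{th1}
If $\ell\to\infty$ and $\eta\to\infty$, then
\[
\frac{N-\E N}{\sigma}\ \xrightarrow{\ d\ }\ Z .
\]
The same holds with no condition on $\eta\in[0,\ell/2]$ along any sequence for which $\sigma/\ell\to\infty$.
\end{theorem}

For $\eta=0$ we describe all possible limits. Under rotations, the space of symmetric matrices on $V_\ell$ splits into irreducible subspaces of dimensions $2j+1$, for $j=0,2,\dots,2\ell$. Let $\{E_{jM}\}_{|M|\le j}$ be orthonormal bases of these subspaces. Let $B_j$ be the projection on the fourth chaos of $\sum_M\langle E_{jM}a,a\rangle^2$, where $a=(a_{\ell m})_m$. This quartic statistic is known in cosmology as the bipolar power spectrum \cite{HaS}. Put
\[
\lambda_{\ell,j}=\frac{\Cov(N,B_j)}{4(2j+1)\,\sigma}.
\]

\begin{theorem}\label{th2}
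Let $\eta=0$. Then $\sup_j|\lambda_{\ell,j}|\lesssim\ell/\sigma\lesssim1$. Along any sequence $\ell\to\infty$ on which $\lambda_{\ell,j}\to\lambda_j$ for every $j$,
\[
\frac{N-\E N}{\sigma}\ \xrightarrow{\ d\ }\ \beta Z+\sum_{j=2,4,6,\dots}\lambda_j\big(\chi^2_{2j+1}-(2j+1)\big),
\qquad \beta^2=1-2\sum_j(2j+1)\lambda_j^2>0,
\]
where $Z$ and the chi-square variables are independent.
\end{theorem}

Every sequence has a subsequence to which Theorem \ref{th2} applies. Both theorems rest on the following reduction principle. Let $N[q]$ be the projection of $N$ on the $q$-th chaos (see \cite{NP}). It vanishes for odd $q$, because $N$ is an even function of $f$. Set
\[
N^\sharp=N-\E N-N[2]-N[4],
\]
and let $d_W$ denote the Wasserstein distance.

\begin{theorem}\label{th3}
There are absolute constants $c,C>0$ such that, for all large $\ell$ and all $0\le\eta\le\ell/2$,
\[
\Var N^\sharp\ge c\,\ell^2,\qquad d_W\Big(\frac{N^\sharp}{\sqrt{\Var N^\sharp}},Z\Big)\le C\ell^{-c}.
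\]
\end{theorem}

\subsection{Discussion}

Theorem \ref{th3} differs from the reduction principles of \cite{CM1,CM2,MRW} in that the higher chaoses are not shown to be negligible. Indeed they cannot be negligible if the Bogomolny--Schmit prediction is correct. We show instead that their sum is Gaussian. We have no control on how its variance is distributed among the chaoses, so the usual truncation to finitely many of them is not available.

For random spherical harmonics, the theorems give an alternative: either the Central Limit Theorem holds, or $\Var N\asymp\ell^2$ along a subsequence. In particular, $N$ is asymptotically Gaussian if its variance carries the logarithmic factor found for the nodal length and the critical points. We do not decide which case occurs, and we do not determine the order of $\sigma$. The fourth cumulant of the limit in Theorem \ref{th2} is $48\sum_j(2j+1)\lambda_j^4$. Hence the Central Limit Theorem for $\eta=0$ is equivalent to $\lambda_{\ell,j}\to0$ for each fixed $j$. A non-Gaussian limit produced by the fourth chaos is known for the nodal length on the torus \cite{MPRW}.

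The idea of the proof is to look for independence in phase space. The field is a sum of independent waves, each with nearly fixed angular momentum, and hence concentrated near a few great circles. We show that long nodal lines are rarer, by a power of their diameter, than the trivial bound allows. It follows that their number is approximately a sum of functions of the individual waves, because two transversal waves overlap in only a few places. The number of short nodal lines is not of this form, but after smoothing, and removal of the low chaoses, it has a small Hessian.

Several ingredients come from earlier work. The stability of nodal lines and the integral-geometric localization are due to Nazarov and Sodin \cite{NS1,NS2}. So is the idea of adding a small independent copy of the field to switch saddles with small critical value \cite{NS3}. Exploring a component and weighting it by its inverse size goes back to Aizenman, Kesten and Newman \cite{AKN}. The principle that a small Hessian implies normality is that of \cite{Ch,NPR}.

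\subsection{Plan of the paper}

Section \ref{sec:cells} introduces the local subspaces and the phase-space cells, and Section \ref{sec:gauss} contains three Gaussian inequalities. In Section \ref{sec:long} we bound the number of long nodal lines and decompose $N$ by scales. The variance bound in Theorem \ref{th3} is proved in Section \ref{sec:lower}, and the limit theorems in Section \ref{sec:proof}. The estimates on angular momentum are proved in the Appendix.

\section{Local Subspaces and Phase-Space Cells}\label{sec:cells}

From now on the sphere has radius $\ell$, so that the wavelength is of order one, and $\ell$ is large. We write $d$ for the distance, $B(x,R)$ for closed caps, $dx$ for area, and $\bar d(x,y)=\min\{d(x,y),d(x,-y)\}$. The norm of $L^p(\mathbb P)$ is $\|\cdot\|_p$, and a bound involving it is asserted for every $p\in[2,\infty)$. The default norm of an operator is its operator norm. Implicit constants may depend on $p$ and on other fixed exponents, such as an arbitrarily large $A$, but not on $\ell$, $\eta$ or the scales.

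Give $H=\bigoplus_{k=\ell-\eta}^\ell V_k$ the inner product for which $f$ is a standard Gaussian vector. Then $f(x)=\langle f,K_x\rangle$ with $\|K_x\|=1$. Let $J=(J_1,J_2,J_3)$ be the angular momentum operators on the complexification of $H$, and let $L=J/\sqrt{k(k+1)}$ on $V_k$, so that $L_1^2+L_2^2+L_3^2=I$. Even functions of a component of $J$ or $L$ are real symmetric operators. With $\hat x=x/\ell$, put
\[
P_{x,R}=\mathbf 1\{|J\cdot\hat x|\le R\}.
\]
This is the projection on the harmonics of order $|m|\le R$ about the axis through $x$. Let $\Pi_{x,R}$ be the projection on the span of the vectors which represent the derivatives of $f$ at $x$ of order at most $R$. A harmonic of order $m$ vanishes to order $|m|$ at the pole, so $\Pi_{x,R}\le P_{x,R}$.

\begin{lemma}\label{one}
For $r,R\ge1$:
\begin{enumerate}
\item[(i)] $\|P_{x,R}P_{y,R}\|\lesssim R^{3/2}(1+\bar d(x,y))^{-1/2}$. In particular $|\langle K_x,K_y\rangle|\lesssim(1+\bar d(x,y))^{-1/2}$.
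\item[(ii)] $\|\int_{B(o,R)}P_{x,r}\,dx\|\lesssim Rr$. In particular $\|\int P_{x,r}\,dx\|\lesssim\ell r$.
\item[(iii)] For fixed $R$, $\|\int\Pi_{x,R}\,dx\|\le C_R\,\ell/(1+\eta)$.
\end{enumerate}
\end{lemma}

For projections $A_x$, Schur's test gives $\|\int A_x\,dx\|\le\sup_x\int\|A_xA_y\|\,dy$. Hence (i) implies
\begin{equation}\label{tensor}
\Big\|\int P_{x,R}^{\otimes3}\,dx\Big\|\lesssim R^{9/2}\ell^{1/2},\qquad
\Big\|\int P_{x,R}^{\otimes5}\,dx\Big\|\lesssim R^{15/2}.
\end{equation}
The next lemma is an analogue of the bilinear restriction estimate for transversal waves.

\begin{lemma}\label{two}
Let $E,E'$ be the spectral projections of one component $L_e$ on sets $S,S'$ such that $||t|-|t'||\ge\rho$ for all $t\in S$, $t'\in S'$. Then, for $R\ge1$,
\[
\Big\|\int (EP_{x,R}E)\otimes(E'P_{x,R}E')\,dx\Big\|\lesssim R^2/\rho .
\]
\end{lemma}

Fix a smooth even function $\chi\ge0$, supported in $(-1,1)$ and equal to $1$ near $0$, with $\sum_{i\in\mathbb Z}\chi(t-i)^2=1$. At scale $\rho$ put $\chi_i(t)=\chi(|t|/\rho-i)$ for $i\ge0$, so that $\sum_i\chi_i^2=1$. A \emph{block function} at scale $\rho$ is one of the smooth even functions $(\chi_i^2+\dots+\chi_j^2)^{1/2}$ with $0\le j-i\le2$.

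Fix $\varepsilon>0$, let $b=\ell^\varepsilon$ and $\rho_1\in[1/b,1]$, and put $\rho_s=\rho_1b^{1-s}$. Let $s_0$ be the last $s$ with $\rho_s\ge\ell^{-1/2}$; it is bounded in terms of $\varepsilon$. Let the axes $e_1,e_2,\dots$ run cyclically through $1,2,3$. A \emph{cell of generation} $s\le s_0$ is an operator
\[
\Theta=\psi_1(L_{e_1})\cdots\psi_s(L_{e_s}),
\]
where $\psi_t$ is a block function at scale $\rho_t$. The cell of generation $0$ is $I$. The \emph{radius} of $\Theta$ is $\varrho=\rho_{s-2}$ if $s\ge3$, and $\varrho=1$ otherwise. Thus $\varrho\le b^3\rho_{s+1}$.

\begin{lemma}\label{cell}
Let $\Theta$ be a cell of generation $s$ and radius $\varrho$, and let $R\ge1$.
\begin{enumerate}
\item[(i)] For each axis $e$ there is an interval $S$ of length $2b\varrho$ with $\|\Theta\,\mathbf 1\{|L_e|\notin S\}\|\lesssim\ell^{-A}$.
\item[(ii)] The set $\Omega_R=\{x:\|P_{x,R}\Theta\|>1/2\}$ has area $O(\ell^2\varrho+\ell R)$. It is empty unless $R\gtrsim1/\varrho$.
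\item[(iii)] If $s\ge1$ and $R'=R+b/\rho_s$, then $\|(I-P_{x,R'})\Theta^*P_{x,R}\|\lesssim\ell^{-A}$.
\end{enumerate}
\end{lemma}

\section{Gaussian Inequalities}\label{sec:gauss}

In this section $\xi,\xi_1,\xi_2,\dots$ are independent standard Gaussian vectors, and $Q_i=I-\E_{\xi_i}$, where $\E_{\xi_i}$ integrates out $\xi_i$. We use the Poincar\'e inequality $\|\Phi-\E\Phi\|_p\lesssim\|\nabla\Phi\|_p$ and the Burkholder--Davis--Gundy (BDG) inequalities for martingales in Hilbert spaces. The constants do not depend on the dimensions.

\begin{lemma}\label{square}
Let $A_x,A'_x$ be orthogonal projections and let $\mu$ be a finite measure.
\begin{enumerate}
\item[(i)] If $\phi_x$ is a function of $A_x\xi_1$, then
\[
\Big\|Q_1\int\phi_x\,d\mu\Big\|_p^2\lesssim\Big\|\int A_x\,d\mu\Big\|\int\|Q_1\phi_x\|_p^2\,d\mu .
\]
\item[(ii)] If $\phi_x$ is a function of $A_x\xi_1$, $A_x'\xi_2$ and $\xi_3$, then
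\[
\Big\|Q_1Q_2\int\phi_x\,d\mu\Big\|_p^2\lesssim\Big\|\int A_x\otimes A'_x\,d\mu\Big\|\int\|\phi_x\|_p^2\,d\mu .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $\xi_i$ as the value at time $1$ of a Brownian motion. Let $\mathcal D_i\Phi$ be the integrand in the It\^o representation of $Q_i\Phi$, regarded as a random element of a vector-valued space $L^2(dt)$. By BDG, $\|Q_1\Phi\|_p\asymp\|\mathcal D_1\Phi\|_p$. Applying this twice, $\|Q_1Q_2\Phi\|_p\asymp\|\mathcal D_2\mathcal D_1\Phi\|_p$. Now $v_x=\mathcal D_1\phi_x$ satisfies $v_x=A_xv_x$. So duality and Cauchy--Schwarz give, pointwise,
\[
\Big\|\int v_x\,d\mu\Big\|^2\le\Big\|\int A_x\,d\mu\Big\|\int\|v_x\|^2d\mu .
\]
Taking the $L^{p/2}$ norm proves (i). For (ii) use $v_x=\mathcal D_2\mathcal D_1\phi_x$, which is fixed by $A_x\otimes A_x'$.
\end{proof}

For a smooth function $X$ of Gaussian variables, put
\[
[X]_p=\big\|\,\|\nabla^2X\|_{\op}\big\|_p .
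\]
This seminorm does not increase when variables are integrated out, or when $X$ is composed with a linear contraction that preserves the Gaussian law. By a \emph{test function} we mean a function $\varphi:\mathbb R\to\mathbb R$ whose first three derivatives are bounded by $1$.

\begin{lemma}\label{hess}
\emph{(i)} $\|X-\E X\|_p\lesssim\|X-\E X\|_2+[X]_p$.

\emph{(ii)} Let $X=X(\xi_1,\dots,\xi_n)$ and $Y_i=Y_i(\xi_i)$ be centred, with $\|X\|_2\lesssim1$ and $\|Y_i\|_4\lesssim n^{-1/2}$. Let $S=X+\sum_iY_i$. Then, for every test function $\varphi$,
\[
|\E\varphi(S)-\E\varphi(\|S\|_2Z)|\lesssim n^{-1/2}+n^{1/2}[X]_2 .
\]
\end{lemma}

\begin{proof}
(i) The Clark--Ocone formula gives $X-\E X=\int_0^1v_t\cdot dB_t=\int_0^1|v_t|\,dW_t$, where $v_t=\E[\nabla X\mid B_t]$ and $W$ is a real Brownian motion. By the Poincar\'e inequality, $\||v_t|-\E|v_t|\|_p\lesssim[X]_p$. Thus $X-\E X$ is within $O([X]_p)$, in $L^p$, of the Gaussian variable $\int_0^1\E|v_t|\,dW_t$. This proves (i).

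(ii) Put $\Lambda=[X]_2$; we may assume $n\Lambda^2\le1$. Run the Brownian motions of $\xi_1,\dots,\xi_n$ one after another, and let $\cF_i$ be generated by the first $i$ of them. As in (i), the increment $\E[X|\cF_i]-\E[X|\cF_{i-1}]$ is within $O(\Lambda)$, in $L^2$, of a centred Gaussian variable $\gamma_i$ which is $\cF_i$-measurable and independent of $\cF_{i-1}$. Hence $\|X-\sum\gamma_i\|_2\lesssim n^{1/2}\Lambda$ and $\sum\E\gamma_i^2\lesssim1$.

The variable $c_i=\E[\gamma_iY_i|\cF_{i-1}]$ is within $O(\Lambda n^{-1/2})$ of $\E[XY_i|\cF_{i-1}]$. The derivative of the latter in a unit direction $h$ of $(\xi_1,\dots,\xi_{i-1})$ is $\E[Y_i\,\partial_hX|\cF_{i-1}]$. By the Poincar\'e inequality in $\xi_i$, this is at most $\|Y_i\|_2\,\E[\|\nabla^2X\|_{\op}^2|\cF_{i-1}]^{1/2}$ in absolute value. A second use of that inequality gives $\|c_i-\E c_i\|_2\lesssim\Lambda n^{-1/2}$.

Now replace the pairs $(\gamma_i,Y_i)$, for $i=n,\dots,1$, by independent Gaussian pairs with the same covariances. We have
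\[
\varphi(z+\gamma+Y)=\varphi(z+\gamma)+\varphi'(z)Y+\varphi''(z)(\gamma Y+\tfrac12Y^2)+O(|Y|\gamma^2+|Y|^3).
\]
Conditioning on $\cF_{i-1}$, the $i$-th replacement costs $O(\E|c_i-\E c_i|+n^{-1/2}\E\gamma_i^2+n^{-3/2})$. Summing over $i$ proves the claim.
\end{proof}

An \emph{exploration} of $\xi$ of length $s$ reveals $\langle\xi,v_1\rangle,\dots,\langle\xi,v_s\rangle$ in turn. Here $v_i$ is a function of the earlier answers, and is either zero or a unit vector orthogonal to $v_1,\dots,v_{i-1}$. Let $\cF_i$ be generated by the first $i$ answers.

\begin{lemma}\label{explore}
For every polynomial $\Phi(\xi)$ with values in a Hilbert space,
\[
\E\big\|\E[\Phi|\cF_s]-\E\Phi\big\|^2\lesssim\log^2(2s)\ \E\big\|\E[\nabla\Phi|\cF_s]\big\|_{\HS}^2 .
\]
\end{lemma}

\begin{proof}
Given $\cF_i$, the vector $\xi$ is standard Gaussian on the orthogonal complement of $v_1,\dots,v_i$. Let $m_i=\E[\nabla\Phi|\cF_i]$. The one-dimensional Poincar\'e inequality, applied at each step, bounds the left side by $\sum_i\E\|m_iv_i\|^2$. As in the Rademacher--Menshov theorem, write $m_i$ as $m_0$ plus $O(\log 2s)$ increments $\Delta_Sm$ over dyadic intervals $S$. Bessel's inequality gives
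\[
\sum_i\|m_iv_i\|^2\lesssim\log(2s)\Big(\|m_0\|_{\HS}^2+\sum_S\|\Delta_Sm\|_{\HS}^2\Big).
\]
Since $m$ is a martingale, the intervals of each length contribute at most $\E\|m_s\|^2_{\HS}$ in expectation.
\end{proof}

\section{Long Nodal Lines and the Decomposition by Scales}\label{sec:long}

\subsection{Stability}

The zero set $\cZ(f)$ is almost surely a finite union of disjoint smooth loops, and their number is $N-1$. We recall some standard facts, in the spirit of \cite{NS1,NS2}.

A unit vector of $H$ is a function bounded by $1$. By Bernstein's inequality, all its derivatives along geodesics are also bounded by $1$. By Sobolev's inequality, the $C^3$ norm of $f$ on a unit cap therefore has a uniform Gaussian tail. For the same reason, if $t_{x,n}$ is the Taylor polynomial of $f$ of degree $n$ in normal coordinates at $x$, then
\begin{equation}\label{taylor}
\big\|\,\|f-t_{x,n}\|_{C^2(B(x,r))}\big\|_p\lesssim e^{-2n}\qquad(1\le r\le\ell,\ n\ge Cr).
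\end{equation}
The Taylor polynomial of degree $2\ell$ determines $f$.

Let $B$ be a cap of radius $r\in[1,\ell]$, or the whole sphere with $r\asymp\ell$, possibly with two marked points. Call $g$ \emph{$\epsilon$-regular} on $B$ if $|g|+|\nabla g|\ge\epsilon$ on $B$, the same holds on $\partial B$ with the tangential derivative, and $|g|\ge\epsilon$ at the marked points. Then
\begin{equation}\label{regular}
\mathbb P(f\text{ is not $\epsilon$-regular on }B)\lesssim r^2\epsilon^{1/2}.
\end{equation}
Indeed, if the $C^2$ norm is at most $\epsilon^{-1/4}$, a failure in $B$ forces $|f|+|\nabla f|\lesssim\epsilon$ on a disc of radius $\epsilon^{5/4}$. The expected area on which this holds is $O(r^2\epsilon^3)$. The boundary and the marked points are similar.

Along a homotopy of regular functions, the zero set moves by an isotopy of $B$. If an $\epsilon$-regular function is perturbed by $\epsilon^2$ in $C^1$, its zero set moves by $O(\epsilon)$. Comparing $f$ with $t_{x,n}$, whose zero set has $O(n^2)$ components in a disc, we obtain for bounded $r$
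\begin{equation}\label{count}
\mathbb P\big(\cZ(f)\cap B(x,r)\text{ has more than }Cn^2\text{ components}\big)\lesssim e^{-cn}.
\end{equation}

Call a functional $F$ of the zero set in $B$ \emph{stable} if $\|F\|_p\lesssim r^C$, and if a perturbation as above changes $F$ by at most $O(\epsilon)$ times the number of loops in $B$. Let $O_\tau$ be the Ornstein--Uhlenbeck semigroup. For a stable functional in $B(x,r)$,
\begin{equation}\label{stable}
\big\|F-\E[F\mid\Pi_{x,R}f]\big\|_p\lesssim R^{-A}\quad(R\ge Cr),\qquad\qquad\|F-O_\tau F\|_2\lesssim r^C\tau^c .
\end{equation}
For the first bound, take $\epsilon=e^{-R/2}$ and compare $F(f)$ with $F(t_{x,R})$ truncated at a large power of $R$. For the second, take $\epsilon=\tau^{1/5}$ and compare $F(f)$ with $F(e^{-\tau}f+\sqrt{1-e^{-2\tau}}f')$, where $f'$ is an independent copy of $f$.

\subsection{Long nodal lines}

Let $\mathcal M_R(x)$ be the number of nodal loops of diameter at least $R/2$ that meet $B(x,R)$. Counting zeros on circles gives the bound $O(R)$. We need to gain a power.

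\begin{proposition}\label{long}
There is $c_0>0$, independent of $p$, such that $\|\mathcal M_R(x)\|_p\lesssim R^{1-c_0}$ for $R\ge1$.
\end{proposition}

\begin{proof}
For points $y,y'$ in a cap $B$, let $\dd_B(y,y')$ be the least number of crossings of $\cZ(f)$ by a path in $B$ from $y$ to $y'$. It is the distance in the adjacency graph of the components of $B\setminus\cZ(f)$, and this graph is a tree. If $d(y,y')=s\le\ell/10$, write $\dd(y,y')$ when $B$ is the cap of radius $s$ about the midpoint. This functional is stable, and \eqref{count} gives $\|\dd(y,y')\|_p\lesssim s$ for $s\ge2$. Put
\[
u(s)=s^{-1}\max\Big\{\E\,\dd(y,y'),\ \tfrac12\sqrt{\Var\dd(y,y')}\Big\}.
\]

\emph{Step 1: Averaging over paths.} Fix a large even integer $n$. For large $s$, let $\bar u$ be the supremum of $u$ on $[s/(3n),2s/n]$. Let $d(y,y')=s'\in[s/2,s]$. Choose $z$ uniformly in the cap of radius $s'/100$ about the midpoint, and divide each of the segments $[y,z]$, $[z,y']$ into $n/2$ equal steps. Let $S(y,y')$ be the average over $z$ of the sum of $\dd$ over the $n$ steps. Then $\dd_B(y,y')\le S(y,y')$ whenever $B$ contains the caps of all the steps. Moreover
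\begin{equation}\label{paths}
\E S(y,y')\le1.02\,s'\bar u,\qquad\sqrt{\Var S(y,y')}\le Cn^{-1/2}s\bar u+C_n .
\end{equation}
The first bound is clear. For the second, the $i$-th vertex $x_i$ from either end has density $O((is/n)^{-2})$ on a cap of radius $O(is/n)$. By Lemma \ref{one}(ii), the average over $z$ of $P_{x_i,Cs/n}$ has norm $O(1/i)$. By \eqref{stable} and Lemma \ref{square}(i), the averaged $i$-th step has standard deviation $O(i^{-1/2}\bar us/n+1)$. Summing over $i$ gives \eqref{paths}.

\emph{Step 2: The tree property.} Taking $s'=s$ gives
\[
\sqrt{\Var\dd(y,y')}\le\|S(y,y')\|_2\le(1.02+Cn^{-1/2})s\bar u+C_n .
\]
Next let $y_1,\dots,y_4$ be the vertices of a square with centre $o$ and diagonals of length $s$. Its side lies in $[s/2,s/\sqrt2]$. The four-point condition for the tree metric $\dd_{B(o,s)}$ gives
\[
\dd(y_1,y_3)+\dd(y_2,y_4)\le\max\{S(y_1,y_2)+S(y_3,y_4),\ S(y_2,y_3)+S(y_4,y_1)\}.
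\]
By \eqref{paths}, $\E\,\dd(y_1,y_3)\le(1.02/\sqrt2+Cn^{-1/2})s\bar u+C_n$. For $n$ large we conclude that $u(s)\le0.8\,\bar u+C_n/s$. Iterating, $u(s)\lesssim s^{-c}$ for some $c\in(0,1)$.

\emph{Step 3: Counting loops.} We may assume that $R$ is large and $R\le2\pi\ell$. Inscribe a regular polygon, with side $r\asymp R^{1/3}$, in the circle of radius $R/100$ about a point $o$. Replace each side by a path realizing $\dd$. The resulting closed path stays within $O(r)$ of the circle and winds once around $o$. A loop counted by $\mathcal M_R(x)$ must cross it if the loop passes within $R/200$ of $o$. Hence $\mathcal M_R(x)\lesssim(R/r)\,\overline{\dd}$, where $\overline\dd$ is the average of $\dd$ over $o\in B(x,2R)$, over rotations of the polygon, and over its sides. By Step 2, $\E\overline\dd\lesssim r^{1-c}$. By \eqref{stable} and Lemmas \ref{one}(ii) and \ref{square}(i),
\[
\|\overline\dd-\E\overline\dd\|_p\lesssim(r/R)^{1/2}r+1\lesssim1 .
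\]
The claim follows with $c_0=c/3$.
\end{proof}

\subsection{The decomposition}

\begin{proposition}\label{scales}
There is $c_1\in(0,1)$ with the following property. Let $D\ge1$. Let $\omega$ be a rotation-invariant function on loops which is $O(1)$-Lipschitz for the Hausdorff distance and satisfies $0\le\omega(\gamma)\lesssim\min\{1,(1+\diam\gamma)/D\}$. Then
\[
\sum_{\gamma\subset\cZ(f)}\omega(\gamma)=\sum_{R}\int F_R(x)\,dx ,
\]
where $R$ runs over powers of two with $1\le R\lesssim\ell$. The field $F_R$ is equivariant under rotations, $F_R(x)$ is a function of $\Pi_{x,R}f$, and
\[
\|F_R(x)\|_p\lesssim R^{-1-c_1}D^{-c_1},\qquad\|F_R(x)-O_\tau F_R(x)\|_2\lesssim R^C\tau^c .
\]
In particular this applies to $N-1$, with $\omega\equiv1$ and $D=1$.
\end{proposition}

\begin{proof}
Take a Lipschitz partition of unity $(\phi_r)$ on $[0,\infty)$, indexed by powers of two, with $\phi_1$ supported in $[0,2]$ and $\phi_r$ in $[r/2,2r]$ for $r>1$. Put
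\[
\Phi_r(x)=\sum_\gamma\omega(\gamma)\,\phi_r(\diam\gamma)\,\frac{(r-d(x,\gamma))_+}{\int(r-d(y,\gamma))_+\,dy}.
\]
Then $\sum_r\int\Phi_r(x)\,dx=\sum_\gamma\omega(\gamma)$. The functional $\Phi_r(x)$ is stable in $B(x,4r)$, or in the whole sphere if $4r>\ell$. Proposition \ref{long}, together with \eqref{count} for $r=1$, gives $\|\Phi_r(x)\|_p\lesssim r^{-1-c_0}\min\{1,r/D\}$.

Write $\Phi_r(x)$ as the sum of $\E[\Phi_r(x)|\Pi_{x,Cr}f]$ and the increments of this conditional expectation as the index $R\ge Cr$ doubles. Let $F_R(x)$ collect all the terms with index $R$. By \eqref{stable}, each increment has norm $O(\min\{R^{-A},D^{-c_0}\})$. The first bound follows with $c_1=c_0/2$. The second follows from \eqref{stable}, because $O_\tau$ commutes with these conditional expectations.
\end{proof}

\section{Non-Degeneracy of the Higher Chaoses}\label{sec:lower}

\begin{proposition}\label{lower}
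$\Var N^\sharp\gtrsim\ell^2$.
\end{proposition}

The proof occupies this section. Fix a small $\delta>0$ and put
\[
\kappa=\lceil\log^2(1/\delta)\rceil,\qquad r=\delta^{-1/4},\qquad D=\delta^{-2/c_1}.
\]
We take $\ell$ large in terms of $\delta$. Until the last step, constants do not depend on $\delta$. We call a quantity \emph{negligible} if it is $O(\delta^A)$ for all $A$. Let $f'$ be an independent copy of $f$, and let $h=(f+\delta f')/\sqrt{1+\delta^2}$, which has the law of $f$. We shall correlate $N(h)$ with a variable $\Psi$ in the eleventh chaos of $f'$.

\subsection{Switches}

In polar coordinates $(t,\theta)$ on the plane, let
\[
g=\mathrm J_2(t)\cos2\theta+\epsilon\,\mathrm J_4(t)\cos4\theta,
\]
where $\mathrm J_n$ are the Bessel functions and $\epsilon>0$ is small. This is a superposition of plane waves of unit frequency, with a non-degenerate saddle at the origin, where $g=0$.

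For all but finitely many $\epsilon$ there is no other singular zero in $B(0,12)$. Indeed, $\partial_\theta g=-2\sin2\theta\,(\mathrm J_2+4\epsilon \mathrm J_4\cos2\theta)$. If the last factor vanishes, then $g=-\epsilon \mathrm J_4(1+2\cos^22\theta)\ne0$, since $\mathrm J_2$ and $\mathrm J_4$ have no common positive zero. If $\sin2\theta=0$, a singular zero is a double zero of $\pm \mathrm J_2+\epsilon \mathrm J_4$. It then lies at one of the finitely many zeros of the Wronskian, and each of these determines $\epsilon$ up to sign.

We have $\mathrm J_2(6)<0$ and $\mathrm J_4>0$ on $(0,6]$. Hence, except at the origin, $g<0$ on the boundary of the sector $\{t\le6,\ |\theta|\le\pi/4\}$ and of the opposite sector. So the component of $\cZ(g)$ through the origin is a figure eight with a positive lobe in each sector. Choose $\epsilon_0>0$ so small that the following holds for all functions within $2\epsilon_0$ of $g$ in $C^2(B(0,12))$. There is exactly one critical point in $B(0,1/10)$, and the function is uniformly regular in the rest of $B(0,12)$. The figure eight becomes two loops if the critical value is negative, and one loop if it is positive.

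A point $z$ is \emph{active} if $|f(z)|+|\nabla f(z)|\le\delta\kappa^2$. A point $y$ within $\pi\ell/4$ of the north pole is a \emph{switch} if:
\begin{enumerate}
\item[(a)] $\nabla f(y)=0$, $|f(y)|\le\delta/10$, and $\|f-g\|_{C^2(B(0,12))}<\epsilon_0$ in some normal coordinates centred within $1/10$ of $y$;
\item[(b)] no active point $z$ satisfies $1\le d(y,z)\le r$ or, when $\eta\ge1$, $d(-y,z)\le r$.
\end{enumerate}
The set $\cY$ of switches depends only on $f$, and is $r$-separated.

The vector $(f,\nabla f)(z)$ has a bounded density. So does its joint law at two points $z,z'$ with $1/2\le d(z,z')\le2r$. Indeed, each degree converges locally to a rescaled Berry wave. For that field the six-dimensional vector is non-degenerate \cite[Lemma A.2]{BMM1}, and its two halves decorrelate at large distances. When $\eta\ge1$ the same holds if $d(-z,z')\le2r$, since both parities carry a fixed fraction of the variance. If the $C^2$ norm of $f$ near an active point is at most $\kappa$, then $|f|+|\nabla f|\lesssim\delta\kappa^2$ on a disc of radius $\delta\kappa$. Comparing areas, we find for any $1/2$-separated set of active points that, in expectation and per unit area,
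\begin{equation}\label{active}
\#\{\text{points}\}\lesssim\delta\kappa^C,\qquad
\#\{\text{pairs at distance in }[0.8,\,r+1]\}\lesssim r^2\delta^2\kappa^C=\delta^{3/2}\kappa^C .
\end{equation}
For $\eta\ge1$, the second bound also holds for pairs with $d(-z,z')\le r$.

Fix a point $o$ and write $f=f_0+f(o)K_o$, where $f_0$ is independent of $f(o)$. The spectrum of every local limit of $f$ contains the unit circle, and $g(0)=0$. So $f_0$ lies in any fixed $C^2$ neighbourhood of $g$ with probability bounded below. On such an event the saddle value is close to $0$ when $f(o)=0$, and its derivative with respect to $f(o)$ is close to $1$. Hence (a) holds near $o$ with probability $\gtrsim\delta$. By \eqref{active},
\begin{equation}\label{many}
\E\,\#\cY\gtrsim\delta\ell^2 .
\end{equation}

\subsection{The test variable}

Let $H_q$ be the Hermite polynomials, and put
\[
\Psi=\sum_{y\in\cY}H_{11}(f'(y)).
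\]
By Lemma \ref{one}(i), the Gram matrix of the vectors $K_y^{\otimes5}$, $y\in\cY$, has bounded norm. In particular $\E\Psi^2\lesssim\ell^2$.

Condition on $f$, and write $\E'$ for expectation over $f'$. Consider an exploration of $f'$ of length $s$. Let $P$ be the projection on the span of the revealed directions, and let $w_y=\|PK_y\|^2$. The first four derivatives of $\Psi$ have mean zero. So five applications of Lemma \ref{explore} give
\begin{equation}\label{psi1}
\E'\big(\E'[\Psi|\cF_s]\big)^2\lesssim\log^{10}(2s)\sum_y\E'\big(\E'[H_6(f'(y))|\cF_s]\big)^2\lesssim\log^{10}(2s)\ \E'\sum_yw_y^6 .
\end{equation}
For the last step, the inner conditional expectation is $O(\langle Pf',K_y\rangle^6+w_y^3)$. Moreover $\langle Pf',K_y\rangle$ is the terminal value of a martingale with conditionally Gaussian increments and total conditional variance $w_y$, so BDG applies.

Suppose that $w_y\ge t$ at $n$ switches. Summing over these points and using Lemma \ref{one}(i),
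\[
nt\le\tr\Big(P\sum K_y\otimes K_y\Big)\le\sqrt s\,\Big(\sum\langle K_y,K_{y'}\rangle^2\Big)^{1/2}\lesssim\sqrt s\,(n+n^{3/2}/r)^{1/2}.
\]
Thus $n\lesssim st^{-2}+s^2r^{-2}t^{-4}$, and so $\sum_yw_y^6\lesssim s+s^2/r^2$. Hence every $\cF_s$-measurable variable $V$ satisfies
\begin{equation}\label{psi2}
|\E'[V\Psi]|\lesssim\log^5(2s)\,(\sqrt s+s/r)\,(\E'V^2)^{1/2}.
\end{equation}
If $P$ is deterministic, the left side of \eqref{psi1} is $11!\,\|\sum_y(PK_y)^{\otimes11}\|^2\lesssim\sum_yw_y^6$, with no logarithm. The projection $P_{x,R}$ has rank at most $2R+1$ on each $V_k$. Applying the counting argument in each degree, and then Jensen's inequality in $k$, gives $\sum_yw_y^6\lesssim R^2$. Therefore
\begin{equation}\label{psi3}
|\E[V\Psi]|\lesssim R\,\|V\|_2\qquad\text{if $V$ is a function of $f$ and }P_{x,R}f' .
\end{equation}

\subsection{The count in a cap}

Let $n_x$ be the number of nodal loops inside $B=B(x,D)$, and let $\cY_x=\cY\cap B(x,D-20)$. If $\eta=0$, assume that $x$ is in the northern hemisphere. We claim that
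\begin{equation}\label{cap}
\E[n_x(h)\Psi]\ge c\,\E\,\#\cY_x-C\delta^{1+1/300}D^2 .
\end{equation}

\emph{Step 1: Localizing the perturbation.} Let $\mathcal A$ consist of $\partial B$ and of the active points of $B(x,D+10)$ at distance more than $1$ from $\cY_x$. Fix a deterministic $1/10$-net of bounded density. Let $\cE$ be a maximal $1$-separated subset of the net points within $1/10$ of $\mathcal A$. Call $e\in\cE$ \emph{crowded} if another point of $\cE$ is within distance $r$. By \eqref{active}, and since $D\ge\delta^{-2}$,
\begin{equation}\label{crowded}
\E\,\#\cE\lesssim\delta\kappa^CD^2,\qquad\E\,\#\{\text{crowded points}\}\lesssim\delta^{3/2}\kappa^CD^2 .
\end{equation}
A point $e$ which is not crowded is far from $\partial B$. By (b), it satisfies $\bar d(e,\cY)\ge r/2$.

For $z\in\cE\cup\cY_x$ choose a cutoff $\theta_z\ge0$, supported in $B(z,2)$ and with bounded derivatives. Do this, using only $f$, so that $\sum_z\theta_z=1$ near $\mathcal A$ and near the caps $B(y,1)$, $y\in\cY_x$. Let $t_z$ be the Taylor polynomial of $f'$ of degree $\kappa$ at $z$, and put
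\[
\tilde h=f+\delta\sum_{e\in\cE}\theta_et_e,\qquad\hat h=\tilde h+\delta\sum_{y\in\cY_x}\theta_yt_y .
\]
By \eqref{taylor}--\eqref{count}, the following hold outside an event of negligible probability:
\begin{itemize}
\item $\|f'\|_{C^2}\le\kappa$ on $B(x,D+20)$, and $\|f'-t_z\|_{C^2(B(z,2))}\le e^{-\kappa}$ for all $z$;
\item $f+\delta f'$ is $e^{-\kappa/2}$-regular on $B$ and on $B(x,D+10)$;
\item $\cZ(h)\cap B(e,3)$ has $O(\kappa^2)$ components for all $e\in\cE$.
\end{itemize}
Work on this event. At active points and on $\partial B$, the $1$-jets of $\hat h$ and $f+\delta f'$ differ by $O(e^{-\kappa})$. Elsewhere both are within $O(\delta\kappa)$ of the $1$-jet of $f$, which has size at least $\delta\kappa^2$. So the linear homotopy between them is regular, and it moves the zero set by less than $1/2$. In particular $n_x(h)=n_x(\hat h)$. Also, if $B(e,2)$ meets $B$, then $\cZ(\tilde h)\cap B(e,2)$ is covered by $O(\kappa^2)$ components of $\cZ(\tilde h)\cap B(e,4)$.

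We have $\tilde h=f$ on $B(y,15)$ for $y\in\cY_x$. The choice of $\epsilon_0$ therefore gives
\begin{equation}\label{split}
n_x(h)=n_x(\tilde h)+\sum_{y\in\cY_x}\big(u_y-\mathbf 1\{f(y)<0\}\big),
\end{equation}
where $u_y$ is the indicator that the saddle of $f+\delta t_y$ near $y$ has negative value.

\emph{Step 2: The switches.} This saddle value is $f(y)+\delta f'(y)+O(\delta^2\kappa^2)$. For $|t|\le1/10$,
\[
\E[\mathbf 1\{Z<t\}H_{11}(Z)]=-H_{10}(t)\,e^{-t^2/2}/\sqrt{2\pi}\ge c>0 .
\]
Hence $\E'[u_yH_{11}(f'(y))]\ge c$ for small $\delta$. The other terms of $\Psi$ contribute $O(\sum_{y'\neq y}\|P_{y,\kappa}K_{y'}\|^{11})=O(\kappa^Cr^{-5})$. Thus $\E'[u_y\Psi]\ge c$.

\emph{Step 3: The other loops.} For a loop $\gamma$ of $\tilde h$ inside $B$, let $\nu(\gamma)$ be the number of discs $B(e,2)$, $e\in\cE$, that it meets. The loops with $\nu(\gamma)=0$ depend only on $f$, so their number is uncorrelated with $\Psi$. Let $\nu_0\asymp\delta^{-1/100}$ be a power of two. The number of the remaining loops is the sum of the following variables, in each of which $\gamma$ runs over the loops that meet $B(e,2)$.
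\begin{itemize}
\item For $e\in\cE$ and each power of two $\nu\ge\nu_0$, let $V_{e,\nu}$ be the sum of $1/\nu(\gamma)$ over the loops with $\nu\le\nu(\gamma)<2\nu$.
\item For crowded $e$, let $V_e'$ be the sum, over the loops with $\nu(\gamma)<\nu_0$, of the inverse of the number of crowded discs met by $\gamma$.
\item For other $e$, let $V_e''$ be the sum of $1/\nu(\gamma)$ over the loops with $\nu(\gamma)<\nu_0$ that meet no crowded disc.
\end{itemize}
To compute $V_{e,\nu}$, reveal the polynomials that determine $\tilde h$ on $B(e,4)$. Then follow each of the $O(\kappa^2)$ curves through $B(e,2)$, revealing $t_{e'}$ on reaching $B(e',2)$. Stop a curve when it closes, leaves $B$, or has met $2\nu$ discs. This is an exploration of length $O(\kappa^4\nu)$, and $V_{e,\nu}\lesssim\kappa^2/\nu$. On the exceptional event we use the same procedure, and return $0$ if it fails or exceeds these bounds. By \eqref{psi2}, and since $\nu\lesssim D^2$,
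\[
\sum_\nu|\E'[V_{e,\nu}\Psi]|\lesssim\kappa^C(\nu_0^{-1/2}+r^{-1})\lesssim\kappa^C\delta^{1/200}.
\]
In the same way, $|\E'[V_e'\Psi]|\lesssim\kappa^C\nu_0$.

For $V_e''$, we also stop a curve when it reaches a crowded disc, without revealing its polynomial. We then reveal $t_{e'}$ at $O(\kappa^2\nu_0)$ points, which are $r$-separated and at $\bar d$-distance at least $r/2$ from $\cY$. The ranges of the corresponding $P_{e',\kappa}$ are almost orthogonal, by Lemma \ref{one}(i) and because $\kappa^C\nu_0r^{-1/2}$ is small. So $w_y\le2\sum_{e'}\|P_{e',\kappa}K_y\|^2$, and $\sum_yw_y^6\lesssim\kappa^C(\nu_0/r)^6\lesssim\delta$. By \eqref{psi1}, $|\E'[V_e''\Psi]|\lesssim\kappa^C\delta^{1/2}$.

By \eqref{crowded}, these three families contribute $O(\delta^{1+1/300}D^2)$ in total.

\emph{Step 4: The exceptional event.} Let $n_x^*$ be the expression for $n_x(h)$ given by \eqref{split} and Step 3. The two agree outside an event of negligible probability, and their $L^4$ norms are $O(D^C)$. By \eqref{stable}, $n_x^*-\E[n_x(h)|\Pi_{x,CD}h]$ has negligible $L^2$ norm. Given $f$, it depends on at most $D^3$ linear functionals of $f'$. So its covariance with $\Psi$ is negligible, by \eqref{psi2}. The same holds for $n_x(h)-\E[n_x(h)|\Pi_{x,CD}h]$: expand it in dyadic increments and apply \eqref{stable} and \eqref{psi3}. This proves \eqref{cap}.

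\subsection{Proof of Proposition \ref{lower}}

Let $|B_D|$ be the area of a cap of radius $D$. Then
\[
N-1=\frac1{|B_D|}\int n_x\,dx+\sum_\gamma\omega(\gamma),\qquad\omega(\gamma)=1-\frac{|\{x:\gamma\subset B(x,D)\}|}{|B_D|}.
\]
We have $\omega(\gamma)\lesssim\min\{1,\diam\gamma/D\}$. Also $\omega$ is Lipschitz, by the coarea formula, because the sets $\{x:\gamma\subset B(x,t)\}$ are convex with perimeter $O(t)$. By Proposition \ref{scales} and \eqref{psi3}, the last sum, evaluated at $h$, has covariance $O(\ell^2D^{-c_1})=O(\delta^2\ell^2)$ with $\Psi$.

Now integrate \eqref{cap}, using $n_{-x}=n_x$ if $\eta=0$, and apply \eqref{many}. For a sufficiently small fixed $\delta$ we get $\E[N(h)\Psi]\gtrsim\delta\ell^2$. The variable $\Psi$ is orthogonal to all polynomials in $h$ of degree at most $10$, and $\E\Psi^2\lesssim\ell^2$. By Cauchy--Schwarz, $\Var N^\sharp\gtrsim\delta^2\ell^2$. \qed

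\section{Proof of the Theorems}\label{sec:proof}

The three theorems will follow from the next statement.

\begin{proposition}\label{main}
Let $\varsigma\ge\|N^\sharp\|_2$, let $X$ be a centred polynomial in $f$ with $\|X\|_2\lesssim\varsigma$, and put $S=(N^\sharp+X)/\varsigma$. Then, for every test function $\varphi$,
\[
|\E\varphi(S)-\E\varphi(\|S\|_2Z)|\lesssim\ell^{-c}+([X]_2/\varsigma)^{1/2}.
\]
\end{proposition}

Let $F_R$ be given by Proposition \ref{scales} with $\omega\equiv1$. We shall use the following consequence of H\"older's inequality, with a large exponent. Suppose that $\|U_x\|_p\lesssim u$ for all $x$ and $p$, and let $w\ge1$. Then
\begin{equation}\label{holder}
\Big\|\sup_\psi\int|U_x|\,\psi(x)\,dx\Big\|_p\le\ell^{o(1)}uw,
\end{equation}
where the supremum is over all $0\le\psi\le1$ with $\int\psi\le w$. In particular, let $M_x$ be random matrices whose operator norms are $O(R^{-1-c_1})$ in every $L^p$. Taking $\psi(x)=\|P_{x,R}v\|\,\|P_{x,R}v'\|$ for unit vectors $v,v'$, and using Lemma \ref{one}(ii), we get
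\begin{equation}\label{matrix}
\Big\|\,\Big\|\int P_{x,R}M_xP_{x,R}\,dx\Big\|_{\op}\Big\|_p\le\ell^{1+o(1)}R^{-c_1}.
\end{equation}

\subsection{Smoothing and the short scales}

Fix a small $a\in(0,1/50)$. Put $\tilde F_R=O_\tau F_R$, where $\tau=\ell^{-1/50}$ if $R\le\ell^a$, and $\tau=\ell^{-A_0}$ otherwise, for a large constant $A_0$. Let $G$ be $\sum_R\int\tilde F_R(x)\,dx$ minus its projection on the chaoses of order at most $4$. The variable $G$ is invariant under rotations. Recall that $\|\nabla^jO_\tau F\|_p\lesssim\tau^{-j/2}\|F\|_p$, with the Hilbert--Schmidt norm on tensors. In particular $\|\nabla G\|_p\lesssim\ell^C$.

A scale $R\le\ell^a$ contributes to $G-N^\sharp$ a term with variance at most
\[
\Big\|\int P_{x,R}^{\otimes5}dx\Big\|\int\|F_R-\tilde F_R\|_2^2\,dx\lesssim\ell^2R^C\tau^{2c}.
\]
This follows by applying \eqref{tensor} to the kernel of each chaos of order at least $5$. The other scales contribute $O(1)$ if $A_0$ is large. So, for $a$ small,
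\begin{equation}\label{smooth}
\|G-N^\sharp\|_2\lesssim\ell^{1-c},\qquad\sigma_G:=\|G\|_2\asymp\|N^\sharp\|_2\gtrsim\ell .
\end{equation}
Put $\alpha=ac_1$. We claim that
\begin{equation}\label{G0}
G=G_0+\sum_{R>\ell^a}\int\tilde F_R(x)\,dx,\qquad[G_0]_p\le\ell^{1-\alpha+o(1)}.
\end{equation}
The term $G_0$ contains the low chaoses subtracted from the scales $R>\ell^a$. These satisfy the bound by hypercontractivity and \eqref{matrix}.

It remains to treat, for $R\le\ell^a$, the projection $G_R$ of $\int\tilde F_R\,dx$ on the chaoses of order at least $5$. Let $M$ be a centred matrix-valued function of $f$, of size $\ell^{O(1)}$. The Maurey--Pisier inequality \cite[Theorem 2.2]{Pi} bounds the $L^p$ norm of $\|M\|_{\op}$ by a constant times that of $\|\sum_ig_i\partial_iM\|_{\op}$, where the $g_i$ are new standard Gaussian variables. By the bound for Gaussian matrix series \cite[Theorem 1.5]{Tr}, the latter is at most $C\sqrt{\log\ell}$ times the $L^p$ norm of
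\[
\max\Big\{\Big\|\sum_i\partial_iM\,\partial_iM^*\Big\|,\ \Big\|\sum_i\partial_iM^*\partial_iM\Big\|\Big\}^{1/2}.
\]
This is the larger of the norms of the two matrices obtained from $\nabla M$ by attaching the new index to the rows or to the columns. Since $\nabla^2G_R$, $\nabla^3G_R$ and $\nabla^4G_R$ are centred, we can apply this three times. Up to logarithms, we are left with $\nabla^5G_R=\int\nabla^5\tilde F_R(x)\,dx$, viewed as a matrix with $i$ row indices and $5-i$ column indices, where $1\le i\le4$. Apply \eqref{holder} with $\psi(x)=\|P_{x,R}^{\otimes i}v\|\,\|P_{x,R}^{\otimes(5-i)}v'\|$. One side has at least three indices, so Lemma \ref{one}(ii) and \eqref{tensor} give
\[
[G_R]_p\le\ell^{o(1)}\tau^{-5/2}\big(\ell R\cdot R^{9/2}\ell^{1/2}\big)^{1/2}\lesssim\ell^{0.9}.
\]
This proves \eqref{G0}.

\subsection{The contribution of a cell}

Use the cells of Section \ref{sec:cells} with $b=\ell^{\alpha/100}$, and put $\Lambda=\ell^{1-\alpha/2}$. For a cell $\Theta$ and a function $F$ on $H$, define
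\[
(\Gamma_\Theta F)(\xi)=\E_{\xi'}F\big(\Theta\xi+(I-\Theta\Theta^*)^{1/2}\xi'\big),\qquad Y_\Theta=\Gamma_\Theta G .
\]
The map $\Gamma_\Theta$ is a contraction on $L^p$. It applies $(\Theta^*)^{\otimes q}$ to the kernel $T_q$ of the $q$-th chaos. If $\Theta$ has generation $s\ge1$, then
\begin{equation}\label{volume}
\|Y_\Theta\|_2\lesssim\sigma_G\sqrt{\rho_s}.
\end{equation}
Indeed, $\|(\Theta^*)^{\otimes q}T_q\|^2\le\tr(\Theta\Theta^*C_q)$, where $C_q$ is the contraction of $T_q$ with itself over $q-1$ indices. The operator $C_q$ is non-negative and has trace $\|T_q\|^2$. By rotation invariance it is scalar on each $V_k$. Finally, $\Theta$ has rank $O(\rho_s\ell)$ on $V_k$.

The main point is that \eqref{volume} also holds for higher moments.

\begin{lemma}\label{moments}
If $\Theta$ is a cell of generation one, then $\|Y_\Theta\|_4\lesssim\sigma_G\sqrt{\rho_1}$.
\end{lemma}

\begin{proof}
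Let $\Theta$ be any cell, of generation $s\ge0$ and radius $\varrho$, and write $Y=Y_\Theta$.

\emph{Step 1: Smooth and rough parts.} With $\Omega_R$ as in Lemma \ref{cell}(ii), write
\[
Y=Y^0+\sum_{R>\ell^a}Y^R,\qquad Y^R=\int_{\Omega_R}\Gamma_\Theta\tilde F_R(x)\,dx .
\]
If $x\notin\Omega_R$, the noise integrated out by $\Gamma_\Theta$ has covariance at least $3/4$ on the range of $P_{x,R}$. Gaussian integration by parts then shows that the Hessian of $\Gamma_\Theta\tilde F_R(x)$ is $\Theta^*P_{x,R}M_xP_{x,R}\Theta$, where $\|M_x\|^2\lesssim\Gamma_\Theta(\tilde F_R(x)^2)$. By \eqref{matrix} and \eqref{G0},
\begin{equation}\label{Y0}
[Y^0]_p\le\ell^{1-\alpha+o(1)}.
\end{equation}
The term $Y^R$ vanishes unless $R\gtrsim1/\varrho$. By Lemmas \ref{square}(i), \ref{one}(ii) and \ref{cell}(ii),
\begin{equation}\label{YR}
\|Y^R-\E Y^R\|_p\lesssim(\ell R)^{1/2}(\ell^2\varrho+\ell R)^{1/2}R^{-1-c_1}\le\ell^{1-\alpha}(1+\varrho\ell/R)^{1/2}.
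\end{equation}
If $s=s_0$ and $Y^R\neq0$, then $\varrho\ell/R\lesssim\varrho^2\ell\le b^6$. So Lemma \ref{hess}(i), applied to $Y^0$, gives
\begin{equation}\label{last}
\|Y\|_p\lesssim\|Y\|_2+\Lambda\qquad(s=s_0).
\end{equation}

\emph{Step 2: Splitting a cell.} Now let $s<s_0$, $\rho=\rho_{s+1}$ and $e=e_{s+1}$. Write $\xi=\sum_i\chi_i(L_e)\xi_i$, with the $\chi_i$ at scale $\rho$ and independent standard Gaussian vectors $\xi_i$. By Lemma \ref{cell}(i) and the Poincar\'e inequality, we can integrate out all the $\xi_i$ outside an interval of $O(b^4)$ indices, with an error $O(1)$ in $L^p$. For $i<j$ in this interval put
\[
Y_{ii}=Q_i\E[Y|\xi_i],\qquad Y_{ij}=Q_iQ_j\E[Y|\xi_i,\dots,\xi_j].
\]
These are the terms of the Hoeffding decomposition, grouped by first and last index. They are orthogonal, and their sum is $Y$ up to the error just mentioned. Let $Y_{\rm near}$ be the sum of the terms with $j-i\le2$, and $Y_{\rm far}$ the sum of the others.

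\emph{Step 3: The far terms.} We claim that
\begin{equation}\label{far}
Y_{\rm far}=X'+X'',\qquad\E X'=0,\qquad[X']_p\lesssim\Lambda,\qquad\|X''\|_p\lesssim\Lambda .
\end{equation}
Take $X'=(Y^0)_{\rm far}$. It is a signed sum of $O(b^8)$ conditional expectations of $Y^0$, so \eqref{Y0} gives the bound on $X'$. For $X''$ it suffices to prove that
\begin{equation}\label{pair}
\|(Y^R)_{ij}\|_p\lesssim b^6\ell^{1-\alpha}\qquad(j-i\ge3).
\end{equation}
If $R\ge\varrho\ell$, this follows from \eqref{YR}. So assume $1/\varrho\lesssim R<\varrho\ell$. Then $\Omega_R$ has area $O(\ell^2\varrho)$.

The variable $\phi_x=\E[\Gamma_\Theta\tilde F_R(x)|\xi_i,\dots,\xi_j]$ depends on $\xi_i$ only through $U_x\xi_i$, where $U_x=P_{x,R}\Theta\chi_i(L_e)$. Let $A_x$ be the spectral projection of $U_x^*U_x$ on $[\ell^{-2A_1},1]$, and define $A_x'$ in the same way from $\chi_j$. Integrate out $(I-A_x)\xi_i$ and $(I-A_x')\xi_j$. If $A_1$ is large, the Poincar\'e inequality shows that this changes $\phi_x$ by $O(\ell^{-10})$ in $L^p$.

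We can write $A_x$ as $U_x^*$ times an operator of norm at most $\ell^{A_1}$. Hence $A_x=EA_x$, where $E$ is the spectral projection of $L_e$ on the support of $\chi_i$. Moreover, Lemma \ref{cell}(iii) for the cell $\Theta\chi_i(L_e)$ gives $\|(I-P_{x,R'})A_x\|\lesssim\ell^{-10}$, where $R'=R+b/\rho\lesssim b^4R$. Therefore
\[
A_x\le EP_{x,R'}E+O(\ell^{-10}),
\]
and likewise for $A'_x$. The supports of $\chi_i$ and $\chi_j$ are separated as in Lemma \ref{two}. So $\|\int A_x\otimes A_x'\,dx\|\lesssim R'^2/\rho\lesssim b^{11}R^2/\varrho$. Lemma \ref{square}(ii) now yields
\[
\|(Y^R)_{ij}\|_p\lesssim(b^{11}R^2/\varrho)^{1/2}(\ell^2\varrho)^{1/2}R^{-1-c_1}+1 .
\]
This proves \eqref{pair}, and hence \eqref{far}. By Lemma \ref{hess}(i) and orthogonality, $\|Y_{\rm far}\|_p\lesssim\|Y\|_2+\Lambda$.

\emph{Step 4: The recursion.} Let $m_s$ be the supremum of $\|Y_\Theta\|_p$ over cells of generation $s$. Each near term is a signed sum of at most four conditional expectations of $Y$. Each of these is zero, or has the law of $Y_{\Theta'}$ for a cell $\Theta'$ of generation $s+1$. The near terms split into nine families of independent centred variables, according to $j-i$ and to $i$ modulo $3$. Rosenthal's inequality gives $\|Y_{\rm near}\|_p\lesssim\|Y\|_2+b^{4/p}m_{s+1}$. With \eqref{volume} and \eqref{last}, we obtain
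\[
m_s\lesssim\sigma_G\sqrt{\rho_s}+\Lambda+b^{4/p}m_{s+1}\quad(1\le s<s_0),\qquad m_{s_0}\lesssim\sigma_G\sqrt{\rho_{s_0}}+\Lambda .
\]
Take $p=8/\alpha$. Since $s_0$ is bounded, $b^{4/p}\le b^{1/2}$ and $b^{s_0-1}\le\ell^{1/2}$, iteration gives $m_1\lesssim\sigma_G\sqrt{\rho_1}+\ell^{1-\alpha/4}$. The first term dominates, because $\sigma_G\gtrsim\ell$ and $\rho_1\ge1/b$.
\end{proof}

\subsection{Proof of Proposition \ref{main} and Theorem \ref{th3}}

Let $3\le n\le\sqrt b$ be an integer, and take $\rho_1=n^{-2}$. Apply Steps 2 and 3 above to $\Theta=I$, keeping all the indices $0\le i\le n^2$. This gives $G=G_{\rm near}+X'+X''$, with $X'$ and $X''$ as in \eqref{far}.

Divide the indices into $n+1$ groups of at most $n$ consecutive ones. There are $O(n)$ near terms that involve two groups. By orthogonality and \eqref{volume}, their sum has $L^2$ norm $O(\sigma_Gn^{-1/2})$. By Lemma \ref{moments}, each near term has $L^4$ norm $O(\sigma_G/n)$. So, by Rosenthal's inequality, the sum of the near terms inside one group has $L^4$ norm $O(\sigma_Gn^{-1/2})$.

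Apply Lemma \ref{hess}(ii) to these group sums and to $X+X'$, all divided by $\varsigma$. Together with \eqref{smooth}, this gives
\[
|\E\varphi(S)-\E\varphi(\|S\|_2Z)|\lesssim\ell^{-c}+n^{-1/2}+n^{1/2}(\Lambda+[X]_2)/\varsigma .
\]
Choose $n=\lfloor\min\{\sqrt b,\ \varsigma/[X]_2\}\rfloor$; if this is less than $3$, there is nothing to prove. Proposition \ref{main} follows.

For Theorem \ref{th3}, take $X=0$ and $\varsigma=\|N^\sharp\|_2$. Mollifying a Lipschitz function at scale $t$ bounds the Wasserstein distance by $O(t+t^{-2}\ell^{-c})$, and we choose $t=\ell^{-c/3}$. The variance bound is Proposition \ref{lower}. \qed

\subsection{Proof of Theorem \ref{th1}}

Write $I_q$ for multiple Wiener--It\^o integrals. Let $T$ be any rotation-invariant symmetric $4$-tensor, regarded also as an operator on $H\otimes H$. The product formula \cite{NP} bounds $\E\tr(\nabla^2I_4(T))^4$ by a constant times the sum of the squared norms of the contractions $T\otimes_iT$, $i=1,2,3$. The contraction over three indices is scalar on each $V_k$. So the contractions with $i=1,3$ have norm $O(\ell^{-1/2}\|T\|_{\HS}^2)$. The one with $i=2$ has norm at most $\|T\|_{\op}\|T\|_{\HS}$. Hence
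\begin{equation}\label{four}
[I_4(T)]_2\lesssim\ell^{-1/4}\|T\|_{\HS}+(\|T\|_{\op}\|T\|_{\HS})^{1/2}.
\end{equation}

Now let $N[4]=I_4(T)$, so that $\|T\|_{\HS}\le\sigma$. The fourth kernel of $F_R(x)$ has norm $O(R^{-1-c_1})$ and is fixed by $\Pi_{x,R}^{\otimes4}$. By Lemma \ref{one}(ii) and (iii),
\begin{equation}\label{opnorm}
\|T\|_{\op}\lesssim\sum_RR^{-1-c_1}\Big\|\int\Pi_{x,R}\,dx\Big\|\lesssim\ell\sum_R\min\Big\{R^{-c_1},\frac{C_R}{1+\eta}\Big\}.
\end{equation}
This is always $O(\ell)$, and it is $o(\ell)$ if $\eta\to\infty$. Since $\sigma\gtrsim\ell$, either hypothesis of Theorem \ref{th1} gives $\|T\|_{\op}=o(\sigma)$. By \eqref{four}, $[N[4]]_2=o(\sigma)$.

The Hessian of $N[2]$ is deterministic and scalar on each $V_k$, so $[N[2]]_2\lesssim\sigma\ell^{-1/2}$. Proposition \ref{main}, with $X=N[2]+N[4]$ and $\varsigma=\sigma$, completes the proof. \qed

\subsection{Proof of Theorem \ref{th2}}

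Let $\eta=0$. By Schur's lemma, the kernel of $N[4]$ is
\[
T=\sum_j\mu_j\sum_ME_{jM}\otimes E_{jM}.
\]
We have $B_j=\sum_MI_4(E_{jM}\otimes E_{jM})$, so $\Cov(N,B_j)=24(2j+1)\mu_j$ and $\lambda_{\ell,j}=6\mu_j/\sigma$. The first assertion thus follows from \eqref{opnorm} and Proposition \ref{lower}. Also $\sum_j(2j+1)\mu_j^2=\|T\|^2_{\HS}\le\sigma^2$, and therefore $\sum_j(2j+1)\lambda_j^2<\infty$. Since $N$ is independent of $\|f\|$, we have $N[2]=0$ and $\mu_0=0$.

By Schur's lemma again, $\sum_ME_{jM}^2=\frac{2j+1}{2\ell+1}I$. The variables $W_{jM}=I_2(E_{jM})/\sqrt2$ are therefore orthonormal, with $[W_{jM}]_2\to0$ for fixed $j$. By Lemma \ref{hess}(ii) and hypercontractivity, they converge jointly, with all moments, to independent standard Gaussian variables. The product formula gives $B_j=2\sum_M(W_{jM}^2-1)+o(1)$ in $L^2$. For fixed $n$ it follows that
\begin{equation}\label{Un}
U_n:=\frac3\sigma\sum_{j\le n}\mu_jB_j=\sum_{j\le n}\lambda_j\sum_M(W_{jM}^2-1)+o(1)\quad\text{in }L^2 .
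\end{equation}
Moreover, both $\Var U_n$ and $\Cov(N/\sigma,U_n)$ tend to $2\sum_{j\le n}(2j+1)\lambda_j^2$.

Write $N[4]-\sigma U_n=I_4(T')$ with $T'$ symmetric. Then $T'$ is invariant and $\|T'\|_{\HS}\lesssim\sigma$. The symmetric kernel of $\sigma U_n$ is a sum over the three pairings of four indices. One pairing cancels the terms $j\le n$ of $T$. As operators on $H\otimes H$, the other two have norm at most $\sum_{j\le n}|\mu_j|\sum_M\|E_{jM}\|_{\op}^2\le C_n\sigma/\ell$. Hence
\[
\|T'\|_{\op}\le\max_{j>n}|\mu_j|+2C_n\sigma/\ell\le\sigma\,(n^{-1/2}+2C_n/\ell).
\]
Let $n=n(\ell)\to\infty$ slowly enough that the following hold:
\[
\|T'\|_{\op}=o(\sigma),\qquad\sum_{j\le n}(2j+1)(\lambda_{\ell,j}-\lambda_j)^2\to0,\qquad\Var(N/\sigma-U_n)\to\beta^2 .
\]
Put $S=(N-\E N)/\sigma-U_n=(N^\sharp+I_4(T'))/\sigma$. By \eqref{four}, $[I_4(T')]_2=o(\sigma)$.

Apply Proposition \ref{main} with $\varsigma=\sigma$, and with $X$ equal to $I_4(T')$ plus $\sigma$ times a fixed linear combination of the $W_{jM}$. The variable $S$ is uncorrelated with the $W_{jM}$. By the Cram\'er--Wold device, $S$ and any finite family of the $W_{jM}$ converge jointly to independent Gaussian variables, the first of variance $\beta^2$. The terms of $U_n$ with $j>n_0$ have total variance $O(\sum_{j>n_0}(2j+1)\lambda_j^2)+o(1)$. Using \eqref{Un} for $U_{n_0}$ and letting $n_0\to\infty$, we obtain the stated limit for $S+U_n$.

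It remains to show that $\beta>0$. If $\sigma/\ell$ is unbounded along the sequence, then all the $\lambda_j$ vanish and $\beta=1$. Otherwise $\beta^2\ge\liminf\Var N^\sharp/\sigma^2>0$, by Proposition \ref{lower}. \qed

\section{Appendix: Estimates on Angular Momentum}

\subsection{Proof of Lemma \ref{one}}

(i) On $V_k$, the matrix of $P_{x,R}P_{y,R}$ consists, up to phases, of the Wigner coefficients $d^k_{mm'}(\theta)$ with $|m|,|m'|\le R$ and $\theta=d(x,y)/\ell$. With $t=\cos\theta$, $u=|m-m'|$ and $v=|m+m'|$, we have
\[
(k+\tfrac12)\,d^k_{mm'}(\theta)^2=(1-t)^u(1+t)^v\,p(t)^2,
\]
where $p$ is an orthonormal Jacobi polynomial with parameters $(u,v)$. The inequality of Erd\'elyi, Magnus and Nevai \cite{EMN} states that, for $t\in[-1,1]$,
\[
(1-t)^{u+1/2}(1+t)^{v+1/2}p(t)^2\le\frac{2e}{\pi}\big(2+\sqrt{u^2+v^2}\big).
\]
So each entry is $O(R^{1/2}\bar d(x,y)^{-1/2})$. The matrix has size $O(R)$, and (i) follows.

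(ii) We work on $V_k$, and may assume $r\le R$. By Schur's lemma $\int P_{x,r}\,dx$ is a scalar of size $O(\ell r)$. So we may also assume $R\le k/16$. Put $b_m=k(k+1)-m(m+1)$. For any function $\psi$, the ladder relations give
\[
\ell^2\Delta_x\,\psi(J\cdot\hat x)=-\sum_e[J_e,[J_e,\psi(J\cdot\hat x)]]=\tilde\psi(J\cdot\hat x),
\]
where $\tilde\psi(m)=b_m(\psi(m+1)-\psi(m))-b_{m-1}(\psi(m)-\psi(m-1))$. Let $g$ be the odd continuous function which equals $t/r$ on $[0,2r]$, is linear on $[2r,4R]$, and vanishes beyond. Define $\psi$ by $\psi(0)=0$ and $b_m(\psi(m+1)-\psi(m))=\ell^2g(m+\frac12)$. Then $|\psi|\lesssim R$ and
\[
\Delta_x\,\psi(J\cdot\hat x)\ge r^{-1}P_{x,r}-R^{-1}I .
\]
Integrate against a non-negative function equal to $1$ on $B(o,R)$, supported in $B(o,2R)$, and with Laplacian $O(R^{-2})$. This gives (ii).

(iii) By Schur's lemma, the integral acts on $V_k$ as the scalar $4\pi\ell^2\tr(\Pi_{x,R}\mathbf 1_{V_k})/(2k+1)$. Take $x$ to be the pole. The $i$-th derivative at $1$ of the $k$-th Legendre polynomial is a polynomial in $k$ of degree $2i$. So the range of $\Pi_{x,R}$ is contained in the sum, over $|m|\le R$, of the spaces of vectors of order $m$ with coefficients $c_m(k)\,q(k)$. Here $q$ is a polynomial of degree at most $2R$, and $c_m(k)^2=(2k+1)(k-|m|)!/(k+|m|)!$. For fixed $R$ and $m$, the numbers $c_m(k)$ are comparable over the window. Also $\max_k|q(k)|^2\le C_R(1+\eta)^{-1}\sum_k|q(k)|^2$. Hence the trace is at most $C_R/(1+\eta)$. \qed

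\subsection{Proof of Lemma \ref{two}}

We work on $V_{k_1}\otimes V_{k_2}=\bigoplus_jV_j$, and mark operators on the two factors by superscripts. The operator $W=\int P_{x,R}\otimes P_{x,R}\,dx$ acts on $V_j$ as the scalar
\[
w_j=\frac{4\pi\ell^2}{2j+1}\sum_{|m|,\,|M-m|\le R}c_M(m)^2,
\]
where $c_M(m)=\langle k_1\,m;\,k_2\,M-m\,|\,j\,M\rangle$ is the Clebsch--Gordan coefficient. By Lemma \ref{one}(ii), $w_j\lesssim\ell R$. Put
\[
\nu_i=k_i(k_i+1),\qquad\nu=j(j+1),\qquad t=\tfrac12(\nu-\nu_1-\nu_2)=\sqrt{\nu_1\nu_2}\,\cos\vartheta,\qquad\Sigma=\nu_1\nu_2-t^2,
\]
with $\vartheta\in[0,\pi]$. Thus $J^{(1)}\cdot J^{(2)}=t$ on $V_j$. We claim that $w_j\lesssim R^2/\sin\vartheta$. We may assume $\sin\vartheta\ge CR/\ell$ for a large constant $C$.

Fix $M$, and write $c=c_M$ and $z=m-M/2$. The eigenvalue equation for $J^{(1)}\cdot J^{(2)}$ is
\[
a_mc(m+1)+a_{m-1}c(m-1)=d_mc(m),
\]
where $a_m^2=(\nu_1-m(m+1))(\nu_2-(M-m)(M-m-1))$ and $d_m=2t-2m(M-m)$. Following Sonin's classical method, consider the energy
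\[
\mathcal H(m)=a_m^2\big(c(m)^2+c(m+1)^2\big)-(d_m+2z)\,a_m\,c(m)c(m+1).
\]
We have $d_{m-1}+2(z-1)=d_m-2z$. So the recurrence gives
\[
\mathcal H(m)-\mathcal H(m-1)=(a_m^2-a_{m-1}^2-2zd_m)\,c(m)^2=\big((\nu_1-\nu_2)M-2\nu z\big)\,c(m)^2 .
\]
The energy vanishes at both ends of the range, where $a_m=0$. Hence the last expression equals $-2\nu(m-\bar m)c(m)^2$, where $\bar m$ is the mean of the probability distribution $c(m)^2$. Therefore $\mathcal H(m)$ is at most $\nu$ times the standard deviation of this distribution.

The variance of this distribution is that of $J^{(1)}_3$ in the state $|j\,M\rangle$. It is at most the value on $V_j$ of
\[
\Big|J^{(1)}-\frac{\nu_1+t}{\nu}\big(J^{(1)}+J^{(2)}\big)\Big|^2=\nu_1-\frac{(\nu_1+t)^2}{\nu}=\frac\Sigma\nu .
\]
So $\mathcal H(m)\le\sqrt{\nu\Sigma}$. On the other hand, if $|m|,|M-m|\le R$, completing the square gives
\[
\mathcal H(m)\ge\big(a_m^2-\tfrac14(d_m+2z)^2\big)c(m)^2=\big(\Sigma+O(\ell^2R^2)\big)c(m)^2\ge\tfrac12\Sigma\,c(m)^2 .
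\]
Thus $c(m)^2\le2\sqrt{\nu/\Sigma}$, and the claim follows.

Now $|L^{(1)}\pm L^{(2)}|^2=2\pm2\cos\vartheta$ on $V_j$. Put $\epsilon=R/\ell$. The two bounds on $w_j$, and the fact that $u\mapsto u^{-1/2}$ is operator decreasing, give
\[
W\lesssim R^2\sum_\pm\big(|L^{(1)}\pm L^{(2)}|^2+\epsilon^2\big)^{-1/2}\le R^2\sum_\pm\big((L_e^{(1)}\pm L_e^{(2)})^2+\epsilon^2\big)^{-1/2}.
\]
On the range of $E\otimes E'$, the right side is at most $2R^2/\rho$. \qed

\subsection{Proof of Lemma \ref{cell}}

Parts (i) and (ii) are trivial if $s\le2$, so let $s\ge3$. Split each of the last three factors of $\Theta$ into its positive and negative halves, unless its support contains $0$. This writes $\Theta$ as a sum of at most eight operators $\Theta'$. Each has a centre $n\in\mathbb R^3$, such that its last factor in $L_e$ is supported within $O(\varrho)$ of $n_e$. The centres differ only in the signs of their coordinates. We claim that, for each fixed integer $q$,
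\begin{equation}\label{local}
\|(L_e-n_e)^q\,\Theta'\|+\|\Theta'(L_e-n_e)^q\|\lesssim\varrho^q .
\end{equation}
Conjugation by $e^{i\phi J_e}$ rotates $L_{e'}$. So, by Duhamel's formula, the $q$-fold commutator of $L_e$ with $e^{itL_{e'}}$ has norm $O((1+|t|)^q\ell^{-q})$. By Fourier inversion, the $q$-fold commutator of $L_e$ with a factor at scale $\rho\ge\ell^{-1/2}$ has norm $O((\rho\ell)^{-q})=O(\varrho^q)$. Moving the powers of $L_e-n_e$ through the product, until they reach the last factor in $L_e$, proves \eqref{local}.

Part (i) follows by taking $q$ large, since $b=\ell^\varepsilon$.

For (ii), it suffices to consider the set where $\|P_{x,R}\Theta'\|>1/16$, and we may assume that $\varrho$ is small. If $|n|<1/2$, then \eqref{local} and $\sum L_e^2=I$ give $\|\Theta'\|\lesssim\varrho$, so this set is empty. Otherwise we use
\[
|n\cdot\hat x|\,\|P_{x,R}\Theta'\|\le\|((n-L)\cdot\hat x)\,\Theta'\|+\|P_{x,R}\,L\cdot\hat x\|\lesssim\varrho+R/\ell .
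\]
The set thus lies in a band of area $O(\ell^2\varrho+\ell R)$.

Next let $u=\Theta'v$ for a unit vector $v\in V_k$, and let $u(m)$ be its coordinates in the eigenbasis of $J\cdot\hat x$. The ladder components $L_\pm$ for this axis are weighted shifts, with weights $a_m\in[1/2,1]$ for $|m|\le k/2$. Let $n_\pm$ be the corresponding components of $n$, so that $|n_+|=|n_-|$. By \eqref{local}, the sequences
\[
a_m|u(m)|-|n_+|\,|u(m+1)|\qquad\text{and}\qquad a_m|u(m+1)|-|n_+|\,|u(m)|
\]
have Euclidean norm $O(\varrho)$. Subtracting, the same holds for $|u(m+1)|-|u(m)|$ on $|m|\le k/2$. So $|u(m)|^2$ has total variation $O(\varrho)$ on this range, and its minimum there is $O(1/\ell)$. Hence $\|P_{x,R}\Theta'\|^2\lesssim R\varrho$; for $R>k/2$ this bound is trivial. This completes (ii).

For (iii), each $L_e$ changes the order $m$ by at most $1$. So a polynomial of degree $q$ in $L_e$ maps the range of $P_{x,R}$ into that of $P_{x,R+q}$. By Jackson's theorem, each $\psi_t$ is within $O(\ell^{-A})$, on $[-1,1]$, of a polynomial of degree at most $b/(s_0\rho_s)$. Replacing the factors of $\Theta^*$ by these polynomials proves (iii). \qed

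\end{document}
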